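\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\extB}{\partial_{\circ}}
\newcommand{\allB}{\partial_{\bullet\circ}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{The number of cutsets and Peierls contours in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Balister and Bollob\'as~\cite{BB}, improving on Lebowitz and Mazel~\cite{LM}, showed that the number of minimal edge-cuts of size $n$ around the origin of $\Z^d$ lies between $(cd)^{n/2d}$ and $(8d)^{2n/d}$. We close this gap: in high dimensions and for large even $n$, the number is $(2ed+O(1))^{n/(2d-2)}$. We also show that the number of Peierls contours is $((2e+o(1))d^2)^{n/2d}$, and that the minority spins of the Ising model cease to percolate at inverse temperature $(\log(2d)+o(1))/4d$. The proofs classify cuts by approximations, as Feldheim and Spinka~\cite{FS} did for odd cutsets.
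\end{abstract}

\maketitle

\section{Introduction and results}

Give $\Z^d$ its nearest-neighbor graph structure, and write $\partial U$ for the set of edges leaving a set of vertices $U$. A finite non-empty set $S\subset\Z^d$ is a \emph{cutset} if $S$ and $S^c$ are both connected. The sets $\partial S$ obtained in this way are the finite minimal edge-cuts of the lattice, also known as primitive Peierls contours. Let $\Cut_n(d)$ be the number of cutsets $S$ which contain the origin and have $|\partial S|=n$. This is the quantity that one must bound in a Peierls argument, and our main result determines its growth in high dimensions.

\begin{thm}\label{thm:cut}
For every sufficiently large $d$ and every even $n\ge n_0(d)$,
\[ (2ed-17)^{\frac{n}{2d-2}} \le \Cut_n(d) \le (2ed)^{\frac{n}{2d-2}} .\]
\end{thm}

We also treat contours which need not be primitive. Say that two edges \emph{touch} if they lie on a common four-cycle, that is, if their dual plaquettes share a $(d-2)$-dimensional face. The edge-boundary of a finite non-empty set is a \emph{contour} if it is connected under this relation. Let $\Cont_n(d)$ be the number of finite sets which contain the origin and whose edge-boundary is a contour with $n$ edges.

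\begin{thm}\label{thm:cont}
For every $\varepsilon>0$, every $d\ge d_0(\varepsilon)$ and every even $n\ge n_0(d,\varepsilon)$,
\[ \big((2e-\varepsilon)d^2\big)^{\frac{n}{2d}} \le \Cont_n(d) \le \big((2e+\varepsilon)d^2\big)^{\frac{n}{2d}} .\]
\end{thm}

The parity assumption is needed because every finite set has an even number of boundary edges.

Our last result concerns the Ising model on $\Z^d$, in which a configuration $\sigma\in\{\pm1\}^{\Z^d}$ has formal weight $\exp(\beta\sum_{\{u,v\}}\sigma_u\sigma_v)$, the sum being over edges. Let $\mu^+_\beta$ be the limit of the measures in boxes with plus boundary conditions.

\begin{thm}\label{thm:ising}
Let $\varepsilon\in(0,1)$, $d\ge d_0(\varepsilon)$ and $\beta>0$.
\begin{enumerate}[(a)]
\item If $e^{-4d\beta}\ge\frac{1+\varepsilon}{2d}$, then $\mu_\beta^+$-almost surely there is an infinite cluster of minus spins.
\item If $e^{-4d\beta}\le\frac{1-\varepsilon}{2d}$, then $\mu_\beta^+$-almost surely there is no such cluster.
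\end{enumerate}
\end{thm}

Part (a) is the comparison argument of Aizenman, Bricmont and Lebowitz~\cite{ABL}, combined with the known asymptotics of the site percolation threshold. The new statement is (b).

The lower bounds come from tree-like sets. The difficulty in the upper bounds is to show that thick sets, whose boundary may be much smaller than their volume, are too few to matter. For this we use the idea behind the enumeration of odd cutsets by Feldheim and Spinka~\cite{FS}. One finds a small family of \emph{approximations}, each of which decides the membership of nearly every vertex near the boundary, and then counts the sets that fit a single approximation.

Two things are needed to apply this idea to arbitrary cutsets. First, a general cutset has thin branches, which no small family can approximate. We separate these from the rest, leaving cutsets in which every vertex has many neighbors on its own side. Second, the approximations in~\cite{FS} rest on the fact that every boundary edge of an odd set has an endpoint incident to at least $d$ boundary edges. This fails along a flat face. We instead explore the boundary while predicting the local density of the set, and record only the wrong predictions. Each of these uses up a definite amount of Dirichlet energy, so there are few of them.

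\subsection{Discussion}

Lebowitz and Mazel~\cite{LM} counted contours in order to locate, up to a constant factor, the temperature below which the low-temperature expansion of the high-dimensional Ising model converges. They obtained an upper bound of the form $d^{O(n/d)}$. Balister and Bollob\'as~\cite{BB} showed that, for large even $n$ and up to factors polynomial in $n$,
\[ (cd)^{n/2d}\le\Cut_n(d)\le(8d)^{2n/d} \qquad\text{and}\qquad (cd)^{n/d}\le\Cont_n(d)\le(Cd)^{2n/d}. \]
To our knowledge these were the best bounds available. They leave a factor of four in the first exponent and a factor of two in the second. Theorems~\ref{thm:cut} and~\ref{thm:cont} show that the lower exponents are correct, and identify the constants. The bounds on $\Cut_n(d)$ are quoted in~\cite{FS} as background for the odd case, where the count is only $(2+o(1))^{n/2d}$. The gap between them is not addressed there. For cutsets and percolation on general graphs, see Easo--Severo--Tassion~\cite{EST} and Hartarsky--Severo--Teixeira~\cite{HST}.

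It was discovered in~\cite{ABL} that in high dimensions the minority spins percolate at some temperatures below the critical one. The Peierls argument with the bound of~\cite{BB} rules this out for $\beta>\log(8d)/d$. Theorem~\ref{thm:ising} gains a factor of four and also finds the second-order term.

The method of approximations is due to Sapozhenko~\cite{Sap}, and was developed on $\Z^d$ by Galvin and Kahn~\cite{GK}. We borrow several other ideas. Encoding a set by the exceptional steps of a deterministic procedure goes back to Kleitman and Winston~\cite{KW}. Lemma~\ref{lem:predict} is a form of the perceptron mistake bound of Novikoff~\cite{Nov}. Online prediction with the Dirichlet norm of a graph was studied by Herbster, Pontil and Wainer~\cite{HPW}. The functional minimized in Section~\ref{sec:decomp} is a discrete version of one studied in image processing by Chan and Esedoglu~\cite{CE}. The sums over trees in Section~\ref{sec:upper} are of the kind familiar from cluster expansions~\cite{KP}. The use of percolation to count lattice animals is also well known, see Georgakopoulos and Panagiotis~\cite{GP}.

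\subsection{Open problems}

Theorem~\ref{thm:cut} determines the base $2ed+O(1)$ up to a bounded additive term. It would be interesting to know whether this base differs by $o(1)$ from the growth constant of site animals. One may also ask for the size of the critical window in Theorem~\ref{thm:ising}, and whether percolation of the minus spins is monotone in $\beta$ inside it.

\subsection{Notation}

We write $N(v)$ for the set of neighbors of $v$, and $v^+:=N(v)\cup\{v\}$. For $U\subset\Z^d$, let $\allB U$ be the set of endpoints of edges in $\partial U$, and let $\extB U:=\allB U\setminus U$. The standard basis is $e_1,\dots,e_d$, and edges are denoted by $f$. Symmetric difference is denoted by $\sd$. Note that $\partial(U\sd W)=\partial U\sd\partial W$, and that a finite set is determined by its edge-boundary.

A set $S$ is \emph{$k$-robust} if every vertex of $S$ has at least $k$ neighbors in $S$ and every vertex of $S^c$ has at least $k$ neighbors in $S^c$.

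{\bf Constants.} The letters $C,c$ stand for positive absolute constants and may differ between occurrences. We assume throughout that $d$ is sufficiently large.

\subsection{Cutsets and isoperimetry}

We begin with some elementary facts.

\begin{lemma}\label{lem:basic}
Let $S\subset\Z^d$ be finite and non-empty, and let $n=|\partial S|$.
\begin{enumerate}[(a)]
\item If $S$ is a cutset and $U$ is a finite set with $\partial U\subset\partial S$, then $U\in\{\emptyset,S\}$.
\item If $0\in S$, then $\partial S$ contains one of the edges $\{ie_1,(i+1)e_1\}$ with $0\le i<n$.
\item If $S$ is a cutset and not a singleton, then $n\ge4d-2$.
\item If $S$ is $k$-robust and $0<k\le d$, then $n\ge dk$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the function $\1_U$ is constant on $S$ and on $S^c$, and it vanishes on $S^c$ since $U$ is finite. Every axis-parallel line which meets $S$ carries at least two edges of $\partial S$. This gives (b), by considering the lines in direction $e_2$ through $0,e_1,\dots,ne_1$. It also gives (c), by considering the lines through two adjacent vertices of $S$. For (d), we have $|S|\ge k$, so the isoperimetric inequality $|\partial S|\ge2d|S|^{1-1/d}$ (see~\cite{LW}) gives $n\ge 2dk^{1-1/d}\ge dk$.
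\end{proof}

\begin{lemma}\label{lem:primitive}
Every finite set $K$ is the symmetric difference of cutsets whose edge-boundaries partition $\partial K$. If $K$ is $k$-robust, then these cutsets can be taken to be $k$-robust.
\end{lemma}

\begin{proof}
Let $U$ be a component of $K$ and let $W$ be a component of $U^c$. Both $W$ and $W^c$ are connected and exactly one of them is finite, so one of them is a cutset. Its edge-boundary is the set of edges between $U$ and $W$. As $(U,W)$ varies, these sets of edges partition $\partial K$, which proves the first claim.

Suppose that $K$ is $k$-robust and let $v\in\allB W$. If $v\in U$, then the neighbors of $v$ in $K$ lie in $U\subset W^c$. If $v\in W$, then $v\notin K$, and the neighbors of $v$ outside $K$ lie in $W$. Vertices outside $\allB W$ have all their neighbors on their own side. Hence $W$ and $W^c$ are $k$-robust.
\end{proof}

We quote two further results. The first is based on the work of Tim\'ar~\cite{Tim}.

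\begin{lemma}[{\cite[Proposition~3.1]{FP}}]\label{lem:connected}
If $S$ is a cutset, then $\allB S$ is connected.
\end{lemma}

\begin{thm}[Heydenreich--Matzke~\cite{HM}]\label{thm:pc}
The critical probability of site percolation on $\Z^d$ is $\frac1{2d}+\frac52\cdot\frac1{(2d)^2}+O(d^{-3})$.
\end{thm}

\subsection{Organization}

Section~\ref{sec:lower} contains the lower bounds. In Section~\ref{sec:upper} we state a bound on the number of robust cutsets (Theorem~\ref{thm:robust}) and a decomposition of general cutsets (Proposition~\ref{prop:decomp}), and derive the upper bounds from them. Section~\ref{sec:ising} derives Theorem~\ref{thm:ising} from the same two statements. The decomposition is constructed in Section~\ref{sec:decomp}, and robust cutsets are counted in Section~\ref{sec:robust}.

\section{The lower bounds}\label{sec:lower}

In both cases we first construct many sets with at most $n$ boundary edges, and then attach a tail to bring the number up to exactly $n$.

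\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:cut}]
Let $H:=\Z^{d-1}\times\{0\}$. Every finite non-empty connected subset of $H$ is a cutset, since each other vertex of $H$ is adjacent to both half-spaces that make up $H^c$.

By Theorem~\ref{thm:pc}, site percolation on $H$ with $p:=1/(2d-5)$ is supercritical. Explore the cluster of the origin one vertex at a time by a fixed rule, and stop when $s$ open vertices have been found. The set of these vertices determines the whole exploration. Fix $\delta>0$. By supercriticality and the law of large numbers, with probability bounded below as $s\to\infty$, the exploration finds $s$ open vertices and at least $(1-\delta)s(1-p)/p$ closed ones. Each such outcome has probability at most $p^se^{-(1-\delta)(1-p)s}$. Since
\[ e^{1-p}/p\ge e(1/p-1)=2ed-6e>2ed-17, \]
we may choose $\delta$ to obtain a number $a>2ed-17$ with the following property: for all large $s$, at least $a^s$ connected subsets of $H$ of size $s$ contain the origin.

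Take $s:=\lfloor n/(2d-2)\rfloor-2d-1$ and let $S$ be one of these sets. Then $|\partial S|\le(2d-2)s+2$, so $M:=n-|\partial S|$ is even and at least $2d(2d-2)$. Hence we can write
\[ M=(2d-2)(i+j+1)-2j \qquad\text{with } 0\le j\le d-2 \text{ and } i\ge j+2. \]
Let $v$ be the lexicographically last vertex of $S$. Add to $S$ the vertices $v+te_1$ for $1\le t\le i$, and then the vertices $v+te_1+e_2$ for $2\le t\le j+2$. Each of the first $i+1$ new vertices increases the size of the boundary by $2d-2$, and each of the last $j$ increases it by $2d-4$. The result is a connected subset of $H$ with $n$ boundary edges. It determines $S$ once $i\le n$ is known. Thus $\Cut_n(d)\ge a^s/n$, which suffices for large $n$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:cont}]
Call two vertices \emph{diagonal neighbors} if they differ by $\pm e_i\pm e_j$ with $i\ne j$. A finite set $S$ which is connected under this relation lies in one bipartition class. Therefore $|\partial S|=2d|S|$, and $\partial S$ is a contour.

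Let $m:=\lfloor\sqrt d\rfloor$. Choose a tree on the labels $1,\dots,m$, and assign to its edges vectors $\pm e_i\pm e_j$ so that no coordinate is used twice. This defines a placement of the labels in $\Z^d$, up to translation. Labels at distance $r$ in the tree differ in exactly $2r$ coordinates. So the placement is injective, and the tree and the vectors can be read off from the labeled image. By Cayley's formula, the number of translation classes of images is at least
\[ T:=\frac{m^{m-2}}{m!}\big(2(d-2m)^2\big)^{m-1}=\big((2e-o(1))d^2\big)^m \qquad\text{as } d\to\infty. \]

Let $r:=\lfloor(n-4d^2)/2dm\rfloor$ and take any sequence of $r$ such classes. Place the first so that its lexicographically first vertex is the origin. Place each later one so that its first vertex is the last vertex of its predecessor plus $e_1+e_2$. The union $S$ determines the sequence, and $\partial S$ is a contour with $2drm$ edges.

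Write $n-2drm=2di+(2d-2)j$ with $0\le j<d<i$, and let $v$ be the last vertex of $S$. Add the vertices $v_t:=v+t(e_1+e_2)$ for $1\le t\le i$, and then the vertices $v_t+e_3$ for $2\le t\le j+1$. Each of the latter has exactly one neighbor in the resulting set. The boundary is still a contour and now has $n$ edges. Hence $\Cont_n(d)\ge T^r$, and the bound follows.
\end{proof}

\section{The upper bounds}\label{sec:upper}

The main input is that robust cutsets are rare.

\begin{thm}\label{thm:robust}
Let $d^{2/3}\le k\le d/2$, let $n\ge1$ and let $f$ be an edge. The number of $k$-robust cutsets $S$ with $|\partial S|=n$ and $f\in\partial S$ is at most
\[ \exp\Big(\frac{Cn}{d}\log\frac dk\Big). \]
\end{thm}

From here until the end of Section~\ref{sec:decomp}, we fix
\[ k:=\frac{d}{\log^2d}, \]
and say \emph{robust} for $k$-robust. For $d$ large, the bound in Theorem~\ref{thm:robust} is at most $d^{n/8d}$, and $n\ge dk$ by Lemma~\ref{lem:basic}(d). Since $\sum_{n\ge dk}d^{-n/8d}\le Cd^{1-k/8}$, we obtain the form in which the theorem will be used.

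\begin{cor}\label{cor:robust}
For every edge $f$, the sum of $d^{-|\partial B|/4d}$ over all robust cutsets $B$ with $f\in\partial B$ is at most $d^{-3}$.
\end{cor}

A \emph{piece} is a set which is either a robust cutset or a singleton. A \emph{decomposition} of $S$ is a sequence $B_1,\dots,B_t$ of distinct pieces such that $S=B_1\sd\cdots\sd B_t$, the robust pieces precede the singletons, and the robust pieces have pairwise disjoint edge-boundaries. An edge of $\Z^d$ then belongs to at most three of the sets $\partial B_i$. For every edge $f$ which belongs to at least two of them, we join the \emph{first two} corresponding pieces by a \emph{link} with label $f$. This defines a multigraph on the pieces, the \emph{link graph}, in which no two robust pieces are adjacent. If there are $\ell$ links, then
\begin{equation}\label{eq:links}
|\partial S|=\sum_{i=1}^t|\partial B_i|-2\ell .
\end{equation}

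\begin{prop}\label{prop:decomp}
Every cutset $S$ has a decomposition such that
\begin{enumerate}[(i)]
\item the link graph is connected;
\item every piece has at most $2k$ links to earlier pieces;
\item every box which contains $S$ contains all the singleton pieces.
\end{enumerate}
\end{prop}

We fix one such decomposition for each cutset. Theorem~\ref{thm:robust} and Proposition~\ref{prop:decomp} are proved in Sections~\ref{sec:robust} and~\ref{sec:decomp}, respectively. We now use them to bound the generating function of cutsets. Put $q:=2d-1$, and define $z_0>0$ by $z_0^{2d-2}=1/(eq)$.

\begin{prop}\label{prop:gf}
For every edge $f$, the sum of $z_0^{|\partial S|}$ over all cutsets $S$ with $f\in\partial S$ is at most $3/q$.
\end{prop}

\begin{proof}
Give a piece $B$ the weight $\omega(B):=z_0^{|\partial B|-2}$, so that a singleton has weight $1/(eq)$. Let $S$ be a cutset with $f\in\partial S$, let $B_1,\dots,B_t$ be its decomposition, and let $\tau(S)$ be the number of spanning trees of the link graph. We claim that
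\begin{equation}\label{eq:spanning}
z_0^{|\partial S|}\le\tau(S)\prod_{i=1}^t\omega(B_i).
\end{equation}
By~\eqref{eq:links}, the left-hand side equals $z_0^2z_0^{-2r}\prod_i\omega(B_i)$, where $r:=\ell-t+1$. So it is enough to show that $\tau(S)\ge z_0^{-2r}$.

Go through the pieces in order. Sort the links from $B_i$ to earlier pieces into groups, according to the component which they enter in the graph induced on $B_1,\dots,B_{i-1}$. Keeping one link from each group produces a spanning tree, and different choices produce different trees. Thus, if $j_1,j_2,\dots$ are the sizes of all the groups, then $\tau(S)\ge\prod_aj_a$ and $r=\sum_a(j_a-1)$. By (ii) we have $j_a\le2k$. Moreover $z_0^{-4k}\le e^{C/\log d}\le2$. Hence $z_0^{-2(j_a-1)}\le j_a$ for every $a$, and~\eqref{eq:spanning} follows.

Next we sum over trees. For a piece $B$ and an edge $f'\in\partial B$, define a \emph{tree planted at $(B,f')$} recursively. It consists of the root $B$ and, for every $f''\in\partial B\setminus\{f'\}$, either nothing or a tree planted at some $(B',f'')$. Here $B'\ne B$ is a piece with $f''\in\partial B'$, and $B'$ must be a singleton if $B$ is robust. All trees are finite, and the weight of a tree is the product of the weights of its nodes.

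Since $f\in\partial S$, the edge $f$ lies in one or three of the sets $\partial B_i$. The last such piece $B$ is not incident to a link with label $f$. Distinct links have distinct labels, so every spanning tree of the link graph, rooted at $B$, is a tree planted at $(B,f)$. This planted tree determines $S$, as the symmetric difference of its nodes, and it determines the spanning tree. By~\eqref{eq:spanning}, the sum in the proposition is at most the total weight of the trees planted at pairs of the form $(B,f)$.

Among trees with at most $h$ levels, let $x_h$ be the total weight of those planted at a given pair $(\{v\},f')$. Let $y_h$ be the total weight of those planted at $(B,f')$, summed over robust $B$. By symmetry, these numbers do not depend on $v$ or $f'$. We have $x_0=y_0=0$ and
\[ x_{h+1}\le\frac{(1+x_h+y_h)^q}{eq},\qquad y_{h+1}\le\sum_{B\text{ robust},\ f'\in\partial B}\omega(B)(1+2x_h)^{|\partial B|}. \]
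Suppose that $x_h\le1/q$ and $y_h\le1/(2q^2)$. Then $1+x_h+y_h\le e^{1/q}$, so $x_{h+1}\le1/q$. Also $z_0^{-2}\le2$ and $z_0(1+2/q)\le d^{-1/4d}$, so Corollary~\ref{cor:robust} gives $y_{h+1}\le2d^{-3}\le1/(2q^2)$. Both bounds therefore hold for all $h$. The total weight is at most $\sup_h(2x_h+y_h)\le3/q$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:cut}]
By Lemma~\ref{lem:basic}(b) and Proposition~\ref{prop:gf},
\[ \Cut_n(d)\le nz_0^{-n}=n(2ed-e)^{\frac n{2d-2}}. \]
This is at most $(2ed)^{n/(2d-2)}$ when $n$ is large.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:cont}]
Let $x:=1/(2d^2)$, and consider $\zeta>0$ with $\zeta^{2d}\le x$. Then $(\zeta/z_0)^{2d}\le C/d$, and in particular $\zeta\le z_0$. By Lemma~\ref{lem:basic}(c) and Proposition~\ref{prop:gf}, the sum of $\zeta^{|\partial B|}$ over the non-singleton cutsets whose boundary contains a given edge is at most
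\[ (\zeta/z_0)^{4d-2}\cdot3/q\le C_0d^{-3}, \]
with $C_0$ an absolute constant. Fix $\zeta$ by $\zeta^{2d}=x-C_0d^{-3}$. The boundary of at most one singleton contains two given edges. Hence, for distinct edges $f',f''$,
\begin{equation}\label{eq:pair}
\sum_{B\text{ cutset},\ f',f''\in\partial B}\zeta^{|\partial B|}\le x .
\end{equation}

Let $S$ be a finite set such that $\partial S$ is a contour containing a given edge $f$. By Lemma~\ref{lem:primitive}, $\partial S$ is partitioned by the boundaries of some cutsets. Declare two of these cutsets adjacent if their boundaries meet a common four-cycle. The resulting graph is connected. Choose a spanning tree, root it at the cutset whose boundary contains $f$, and label each of its edges by a four-cycle which witnesses the adjacency.

An edge-boundary contains an even number of the edges of any four-cycle. So each label has two edges in the boundary of the parent and its other two edges in the boundary of the child, and distinct children have distinct labels. For the same reason, $\partial B$ meets at most $(d-1)|\partial B|$ four-cycles, since each edge lies on $2d-2$ of them.

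Put $z:=\zeta e^{-1/2d}$ and give a node $B$ the weight $z^{|\partial B|}$. Consider all labeled trees of cutsets which obey the rule just described. Let $x_h$ be the maximum, over pairs of distinct edges, of the total weight of the trees with at most $h$ levels whose root has both edges in its boundary. If $x_h\le x$, then the trees with root $B$ and at most $h+1$ levels have total weight at most
\[ z^{|\partial B|}(1+x)^{(d-1)|\partial B|}\le\zeta^{|\partial B|}. \]
By~\eqref{eq:pair} and induction, $x_h\le x$ for all $h$. A tree determines $S$, so
\[ \sum_Sz^{|\partial S|}\le\sum_{B\text{ cutset},\ f\in\partial B}\zeta^{|\partial B|}\le1 . \]
Lemma~\ref{lem:basic}(b) now gives $\Cont_n(d)\le nz^{-n}$, and $z^{-2d}=2ed^2+O(d)$.
\end{proof}

\section{Percolation of minority spins}\label{sec:ising}

In this section we prove Theorem~\ref{thm:ising}. Put $z:=e^{-2\beta}$ and $p_0:=z^{2d}/(1+z^{2d})$. Given all other spins, a spin is minus with probability at least $p_0$. The minus spins therefore dominate site percolation with parameter $p_0$, and part (a) follows from Theorem~\ref{thm:pc}.

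In part (b), the plain Peierls sum may diverge. We recover the missing factor of $e$ by using the fact that a minus cluster is surrounded by plus spins.

\begin{lemma}\label{lem:weighted}
For every $\varepsilon\in(0,1)$ there is $\delta\in(0,1)$ such that the following holds for $d\ge d_0(\varepsilon)$ and $z^{2d}\le(1-\varepsilon)/2d$. For every box $\Lambda$, edge $f$ and integer $n$,
\[ \sum_Sz^{|\partial S|}(1-p_0)^{|\Lambda\cap\allB S|}\le2(1-\delta)^{n/2d}, \]
where the sum is over cutsets $S\subset\Lambda$ with $f\in\partial S$ and $|\partial S|=n$.
\end{lemma}

\begin{proof}
Let $S$ be as in the sum. Let $K$ be the symmetric difference of its robust pieces, and let $D\subset\Lambda$ be the union of its singleton pieces. Write
\[ b:=|\partial K|,\qquad s:=|D|,\qquad t:=|\Lambda\cap\extB D|\le2ds. \]
By~\eqref{eq:links} and Proposition~\ref{prop:decomp}(ii),
\[ b+(2d-4k)s\le n\le b+2ds. \]
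Every edge of $\partial D$ lies in $\partial S$ or in $\partial K$, so $|\Lambda\cap\allB S|\ge t-b$.

Put $p:=1/2d$ and $u:=z^{2d}/p\le1-\varepsilon$. As $d\to\infty$, uniformly in $u$,
\[ \frac{z^{2d-4k}}{p}\Big(\frac{1-p_0}{1-p}\Big)^{2d}=ue^{1-u}+o(1), \]
where we used that $k=o(d/\log d)$. Since $ue^{1-u}\le(1-\varepsilon)e^\varepsilon<1$, this is at most $1-2\delta$ for some $\delta=\delta(\varepsilon)>0$. Using $p_0\le p$ and $t\le2ds$, we conclude that the summand corresponding to $S$ is at most
\begin{equation}\label{eq:summand}
\Big(\frac z{1-p}\Big)^b(1-2\delta)^s\,p^s(1-p)^t .
\end{equation}

We compare this with the probability of an outcome of a random process. The process keeps a queue of vertices and edges, and tests each of them at most once, in a fixed order of priority. Initially the queue holds $f$ and its endpoints.
\begin{itemize}
\item A tested vertex is \emph{accepted} with probability $p$ if it lies in $\Lambda$, and is never accepted otherwise. If it is accepted, its neighbors and incident edges join the queue.
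\item A tested edge $f'$ is ignored if it lies in the boundary of a cutset drawn earlier. Otherwise, each robust cutset $B$ with $f'\in\partial B$ is \emph{drawn} with probability $d^{-|\partial B|/4d}$, and nothing is drawn with the remaining probability. If $B$ is drawn, the vertices of $\allB B$ join the queue.
\end{itemize}
By Corollary~\ref{cor:robust}, the second rule is well defined, and the remaining probability is at least $1-d^{-3}$.

Consider the run in which a tested vertex is accepted exactly when it lies in $D$, and a tested edge which is not ignored draws the robust piece of $S$ whose boundary contains it, or nothing if there is no such piece. The edge $f$ lies in the boundary of some piece and the link graph is connected, so this run finds all the pieces of $S$ and then stops. In particular, different cutsets correspond to disjoint events. The run rejects at most $t+2b+2$ vertices of $\Lambda$ and tests at most $2ds+1$ edges. Its probability is therefore at least
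\[ \tfrac12\,p^s(1-p)^{t+2b}(1-d^{-3})^{2ds}\,d^{-b/4d}. \]
Since $z\le d^{-1/2d}$, the ratio of~\eqref{eq:summand} to this probability is at most
\[ 2\Big(\frac{d^{-1/4d}}{(1-p)^3}\Big)^b\Big(\frac{1-2\delta}{(1-d^{-3})^{2d}}\Big)^s\le2(1-\delta)^{b/2d+s}\le2(1-\delta)^{n/2d}. \]
The probabilities sum to at most $1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ising}(b)]
Consider the model in a box $\Lambda\ni0$ with plus boundary conditions. If $\sigma_0=-1$, let $\mathbf S\subset\Lambda$ be the cutset obtained by filling the holes of the minus cluster of the origin. On the event $\mathbf S=S$, flipping all spins in $S$ is an injective operation. It multiplies the weight by $z^{-|\partial S|}$ and makes every spin in $\allB S$ plus. Hence this event has probability at most $z^{|\partial S|}(1-p_0)^{|\Lambda\cap\allB S|}$.

By Lemma~\ref{lem:basic}(b) and Lemma~\ref{lem:weighted}, the probability that $|\partial\mathbf S|=n$ is at most $2n(1-\delta)^{n/2d}$. By the isoperimetric inequality, the probability that the minus cluster of the origin has at least $r$ vertices thus tends to $0$ as $r\to\infty$, uniformly in $\Lambda$. This event depends on finitely many spins, so the same holds under $\mu_\beta^+$. Translation invariance completes the proof.
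\end{proof}

\section{Decomposing a cutset}\label{sec:decomp}

This section proves Proposition~\ref{prop:decomp}. We smooth the cutset by a minimization, and then restore the altered vertices one at a time in a suitable order.

\begin{proof}[Proof of Proposition~\ref{prop:decomp}]
Let $\theta:=2d-2k$, and choose a finite set $K$ which minimizes
\[ |\partial K|+\theta\,|S\sd K| . \]
A minimizer exists because only finitely many values below any given bound are attained. Put $D:=S\sd K$.

If a vertex has $j$ neighbors on its own side of $K$, then moving it to the other side changes $|\partial K|$ by $2j-2d$ and increases the second term by at most $\theta$. By minimality, $j\ge k$. So $K$ is robust, and Lemma~\ref{lem:primitive} expresses it as a symmetric difference of robust cutsets whose boundaries partition $\partial K$. These will be the robust pieces.

Suppose that a box $\Lambda$ contains $S$. Considering each axis-parallel line separately shows that $|\partial(K\cap\Lambda)|\le|\partial K|$. Minimality then forces $K\subset\Lambda$, and so $D\subset\Lambda$.

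We now order $D$. For $A\subset D$, define $F(A):=|\partial(K\sd A)|-|\partial K|$. Since $S\sd(K\sd A)=D\setminus A$, minimality gives $F(A)\ge\theta|A|$. The function $F$ is a polynomial of degree at most two in the indicators $\1_A(v)$, with $F(\emptyset)=0$ and $F(\{v\})\le2d$. Therefore
\[ \sum_{v\in A}\big(F(A)-F(A\setminus\{v\})\big)=2F(A)-\sum_{v\in A}F(\{v\})\ge(2\theta-2d)|A|=(2d-4k)|A| . \]
So every non-empty $A\subset D$ has a vertex $v$ with $F(A)-F(A\setminus\{v\})\ge2d-4k$. Removing such vertices repeatedly, and reversing the order, we obtain an enumeration $v_1,\dots,v_s$ of $D$ for which the sets $K_i:=K\sd\{v_1,\dots,v_i\}$ satisfy
\[ |\partial K_i|-|\partial K_{i-1}|\ge2d-4k . \]
The left-hand side is $2d-2j_i$, where $j_i$ is the number of edges of $\partial K_{i-1}$ at $v_i$. Thus $j_i\le2k$.

The robust pieces, followed by $\{v_1\},\dots,\{v_s\}$, form a decomposition of $S$. An edge at $v_i$ labels a link from $\{v_i\}$ to an earlier piece if and only if it lies in the boundary of exactly one earlier piece. It lies in the boundary of at most two, so this happens if and only if it belongs to $\partial K_{i-1}$. Hence (ii) and (iii) hold.

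Finally, let $X$ be a component of the link graph and let $S_X$ be the symmetric difference of its pieces. The two ends of a link are both in $X$ or both outside it. So an edge can belong to $\partial S_X$ only if it lies in the boundaries of one or three pieces altogether, that is, only if it belongs to $\partial S$. By Lemma~\ref{lem:basic}(a), $S_X\in\{\emptyset,S\}$. The symmetric difference of all the sets $S_X$ is $S$, so $S_X=S$ for some $X$. The pieces of this component, in the inherited order, form a decomposition of $S$. Its link graph is $X$, because the first two pieces containing an edge are kept or discarded together, and at most one piece remains if they are discarded. This decomposition satisfies (i)--(iii).
\end{proof}

\section{Counting robust cutsets}\label{sec:robust}

It remains to prove Theorem~\ref{thm:robust}. In this section $k$ is any number with $d^{2/3}\le k\le d/2$, and we may assume that $n\ge dk$ by Lemma~\ref{lem:basic}(d).

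Adapting a definition from~\cite{FS}, we call a triple $A=(A_\bullet,A_\circ,A_*)$ of disjoint finite subsets of $\Z^d$ an \emph{approximation}. It \emph{approximates} a finite set $S$ if
\[ A_\bullet\subset S,\qquad A_\circ\subset S^c,\qquad \allB S\subset A_\bullet\cup A_\circ\cup A_* . \]
The vertices of $A_*$ are the undecided ones. The first of the next two propositions bounds the number of sets that fit one approximation, and the second bounds the number of approximations needed.

\begin{prop}\label{prop:given}
An approximation $A$ with $|A_*|\le4n/k$ approximates at most $\exp\big(\frac{Cn}d\log\frac dk\big)$ finite sets $S$ with $|\partial S|=n$.
\end{prop}

\begin{prop}\label{prop:family}
For every edge $f$ there is a family $\cA$ of approximations, each with $|A_*|\le4n/k$, such that
\[ |\cA|\le\exp\Big(\frac{Cn\log d}{k^2}\Big) \]
and every $k$-robust cutset $S$ with $|\partial S|=n$ and $f\in\partial S$ is approximated by a member of $\cA$.
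\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Multiply the two bounds, and note that $(\log d)/k^2\le C/d$ and $\log(d/k)\ge\log2$.
\end{proof}

\subsection{Preliminaries}

For a finitely supported $g\colon\Z^d\to\mathbb R$, let $\cE(g):=\sum_{\{u,v\}}(g(u)-g(v))^2$, where the sum is over edges. Thus $\cE(\1_S)=|\partial S|$.

\begin{lemma}\label{lem:functionals}
There is an absolute constant $C_1\ge1$ such that, for all finitely supported $g$ and all $v$,
\[ g(v)^2\le\frac{C_1}{d}\,\cE(g) \qquad\text{and}\qquad \Big(\sum_{u\in N(v)}g(u)\Big)^2\le C_1\,\cE(g). \]
\end{lemma}

\begin{proof}
Let $P$ be the transition operator of simple random walk and let $G:=\sum_{j\ge0}P^j$ be its Green function. It is classical that $G(0,0)=1+O(1/d)$, see~\cite{Mon}. We have $\cE(g)=2d\langle g,(I-P)g\rangle$. The Cauchy--Schwarz inequality in Fourier space therefore gives, for finitely supported $\varphi$,
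\[ \langle\varphi,g\rangle^2\le\frac{\langle\varphi,G\varphi\rangle}{2d}\,\cE(g). \]
For $\varphi=\1_{\{v\}}$ we have $\langle\varphi,G\varphi\rangle=G(0,0)$. For $\varphi=\1_{N(v)}=2dP\1_{\{v\}}$ we have
\[ \langle\varphi,G\varphi\rangle=4d^2\sum_{j\ge2}P^j(0,0)=4d^2\big(G(0,0)-1\big)\le Cd. \qedhere \]
\end{proof}

Let $\cL$ be a family of linear functionals on the finitely supported functions, let $\eta>0$, and consider the following game. A finite set $S$ is hidden from a predictor. In each round the predictor is shown some $L\in\cL$, chosen in an arbitrary way, and guesses the value of $L(\1_S)$. If the guess is off by more than $\eta$, the round is a \emph{mistake} and the predictor is told the true value. Otherwise the predictor is told nothing more.

\begin{lemma}\label{lem:predict}
Suppose that $L(g)^2\le\kappa\,\cE(g)$ for all $L\in\cL$ and all finitely supported $g$. Then there is a deterministic predictor which, for every finite $S$, makes at most $\kappa|\partial S|/\eta^2$ mistakes.
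\end{lemma}

\begin{proof}
Complete the space of finitely supported functions to a Hilbert space with norm $\|g\|^2=\cE(g)$. Each $L\in\cL$ is the inner product with a vector $\varphi_L$ satisfying $\|\varphi_L\|^2\le\kappa$. Let $h$ be the orthogonal projection of $\1_S$ onto the span of the vectors $\varphi_L$ from all earlier mistakes. The predictor can compute $h$ from the values it has been told. When shown $L$, it guesses $L(h)$.

Suppose that this is a mistake, and let $h'$ be the new projection. Then $L(h')=L(\1_S)$, and so
\[ \|h'\|^2-\|h\|^2=\|h'-h\|^2\ge\frac{L(h'-h)^2}{\kappa}>\frac{\eta^2}{\kappa}. \]
Initially $h=0$, and always $\|h\|^2\le\|\1_S\|^2=|\partial S|$.
\end{proof}

The \emph{record} of a game is the list of the rounds in which mistakes occurred, together with the values revealed in them. Suppose that there are at most $Q$ rounds, at most $m$ mistakes, where $0<m\le Q$, and at most $r$ possible values for each mistake. Then the number of possible records is at most
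\begin{equation}\label{eq:records}
\sum_{j\le m}\binom Qjr^j\le\Big(\frac{erQ}{m}\Big)^m .
\end{equation}

\subsection{Counting sets with a given approximation}

\begin{proof}[Proof of Proposition~\ref{prop:given}]
Let $S$ be approximated by $A$. The edges of $\partial S$ are exactly the edges inside $A_\bullet\cup A_\circ\cup A_*$ with one endpoint in $S$ and one outside. So $S$ is determined by $A$ and $S\cap A_*$.

Go through the vertices $v\in A_*$ in a fixed order, and play the game with the functionals $g\mapsto g(v)$ and with $\eta=1/3$. A guess which is not a mistake determines $\1_S(v)$ by rounding. Hence the record determines $S\cap A_*$. By Lemmas~\ref{lem:functionals} and~\ref{lem:predict}, there are at most $m:=9C_1n/d$ mistakes. Apply~\eqref{eq:records} with $r=2$ and $Q:=\lceil9C_1n/k\rceil$, which is at least $m$ and at least $|A_*|$. Since $Q/m\le2d/k$, the bound follows.
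\end{proof}

\subsection{Constructing approximations}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
Let $S$ be a $k$-robust cutset with $|\partial S|=n$ and $f\in\partial S$. We play the game with the functionals $L_v(g):=\sum_{u\in N(v)}g(u)$ and with $\eta=k/4$, and refer to a round with $L_v$ as a \emph{query} of $v$. Let $a(v)$ be the revealed value if the query is a mistake, and the guess otherwise. In either case,
\[ \big|a(v)-|N(v)\cap S|\big|\le k/4 . \]
Place a queried vertex $v$ in $A_\bullet$ if $a(v)>2d-3k/4$, in $A_\circ$ if $a(v)<3k/4$, and in $A_*$ otherwise.

A vertex of $A_\bullet$ has fewer than $k$ neighbors outside $S$, so it lies in $S$ by robustness. In the same way, $A_\circ\subset S^c$. A vertex of $A_*$ has at least $k/2$ neighbors in $S$ and at least $k/2$ in $S^c$, so it is incident to at least $k/2$ edges of $\partial S$. This shows that $|A_*|\le4n/k$.

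We now specify the queries. At any stage, call a queried vertex \emph{active} if it lies in $A_*$ or is an endpoint of an edge between $A_\bullet$ and $A_\circ$. By the previous paragraph, active vertices belong to $\allB S$. Fix an enumeration of $\Z^d$ and an endpoint $x$ of $f$. First query the vertices of $x^+$. Then, as long as some vertex within distance $3$ of an active vertex has not been queried, query the first such vertex. Every queried vertex is within distance $3$ of $\allB S$, so the procedure stops after at most $Q:=2n(2d+1)^3$ queries. Let $A(S)$ be the resulting triple.

We claim that $A(S)$ approximates $S$. It only remains to check that every vertex of $\allB S$ is queried. Call $v\in\allB S$ \emph{complete} if all of $v^+$ is eventually queried. The vertex $x$ is complete. Let $v$ be complete, and choose $u$ with $\{u,v\}\in\partial S$. Both $u$ and $v$ are queried. Either one of them lies in $A_*$, or one lies in $A_\bullet$ and the other in $A_\circ$. In both cases one of them becomes active, so every vertex within distance $2$ of $v$ is queried. Hence every neighbor of $v$ in $\allB S$ is complete. By Lemma~\ref{lem:connected}, all vertices of $\allB S$ are complete, which proves the claim.

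Let $\cA$ be the family of all the triples $A(S)$. The predictor is deterministic, and each query is chosen using only the earlier values $a(v)$. So the whole procedure can be replayed from its record, and the record determines $A(S)$. By Lemmas~\ref{lem:functionals} and~\ref{lem:predict}, there are at most $m:=16C_1n/k^2\le Q$ mistakes. Each reveals one of $2d+1$ values. By~\eqref{eq:records},
\[ |\cA|\le\Big(\frac{e(2d+1)Q}{m}\Big)^m\le(Cd^6)^m\le\exp\Big(\frac{Cn\log d}{k^2}\Big). \qedhere \]
\end{proof}

\end{document}
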